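\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{questionA}{Question A}
\newtheorem*{theoremM}{Theorem M}
\newtheorem*{theoremMp}{Theorem M$'$}
\newtheorem*{corollaryC}{Corollary C}

\title[Splitting fields of characteristic series]{Splitting fields of characteristic series of $U_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $p$-adic meromorphic function satisfies the $p$-adic Riemann hypothesis if its zeros and poles generate a finite extension of $\Q_p$. For the characteristic series of $U_p$ this is known in some weights. We show that it is false in general. If $p\geq17$ does not divide $691\,\tau(p)$, then for each odd integer $k$ the $U_p$-eigenvalues of overconvergent modular forms of weight $k$ and level $\Gamma_1(p)$ generate an infinite extension of $\Q_p$. If $p\equiv1\bmod4$, this extension contains the maximal pro-$2$ extension of $\Q_p$, so it is infinitely ramified. The same holds for all non-integral weights in $\Z_p$. We deduce that Dwork's unit root $L$-function of the universal elliptic curve violates the hypothesis at all but countably many even $p$-adic weights.
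\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $p$ be an odd prime and let $N$ be coprime to $p$. By a \emph{weight} we mean a pair $(\kappa,\nu)\in\Z_p\times\Z/(p-1)$, viewed as the character $\omega^\nu\langle\,\cdot\,\rangle^\kappa$ of $\Z_p^\times$. We call it even if $\nu$ is even. Let
\[
D(\kappa,\nu;T)=\det(1-TU_p)
\]
be the characteristic series on overconvergent modular forms of this weight and of tame level $\Gamma_1(N)$. For an integer $\kappa$, these are the forms of weight $\kappa$ and level $\Gamma_1(Np)$ whose character at $p$ is $\omega^{\nu-\kappa}$.

For $N\geq4$ the series $D$ is related to a zeta function. If $\mathfrak p$ is a closed point of the ordinary locus of $Y_1(N)_{\F_p}$, let $\pi_{\mathfrak p}\in\Z_p^\times$ be the unit root of Frobenius of the elliptic curve over $\mathfrak p$. The unit root $L$-function, introduced by Dwork \cite{Dwo}, satisfies
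\begin{equation}\label{unit}
L(\kappa,\nu;T)=\prod_{\mathfrak p}\bigl(1-\omega(\pi_{\mathfrak p})^\nu\langle\pi_{\mathfrak p}\rangle^\kappa T^{\deg\mathfrak p}\bigr)^{-1}
=\frac{D(\kappa+2,\nu+2;T)}{D(\kappa,\nu;pT)}
\end{equation}
(see \cite{Col2} and section 2 of \cite{Wan1}).

In \cite{Wan1,Wan2}, Wan proposed a $p$-adic Riemann hypothesis for these functions. His conjecture 2.8 in \cite{Wan1} bounds the denominators of the slopes, and his question 2.10 asks for a bound on the degrees of the parts of pure slope. Since $\Q_p$ has finitely many extensions of each degree, a bound on the number of zeros of each slope would put all the zeros in one finite extension. That is the form of the hypothesis used by Wan--Haessig \cite{WH} for zeta functions of cycles, and it is the form that we study.

\begin{questionA}
For a fixed weight, do the zeros of $D(\kappa,\nu;T)$, or the zeros and poles of $L(\kappa,\nu;T)$, generate a finite extension of $\Q_p$? Do they at least generate a finitely ramified one?
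\end{questionA}

\subsection{Slopes}
The evidence for a positive answer comes from slopes. For $p=2$ and $N=1$, Buzzard--Calegari \cite{BC} proved that the slopes in weight $0$ are distinct, so that all eigenvalues lie in $\Q_2$. Near the boundary of weight space, Liu--Wan--Xiao \cite{LWX} proved for definite quaternion algebras that the slopes have bounded multiplicities. Buzzard \cite{Buz} asked a related question about the fields generated by classical eigenforms of varying weight.

The most precise information on slopes is the ghost conjecture of Bergdall--Pollack \cite{BP}. It was proved by Liu--Truong--Xiao--Zhao \cite{LTXZ1,LTXZ2} under the following hypothesis.

\begin{itemize}
\item[(H)] We have $p\geq11$, and there is an absolutely irreducible mod $p$ Galois representation $\bar r$, modular of level $\Gamma_0(N)$, whose restriction to a decomposition group at $p$ is reducible, with semi-simplification on inertia a twist of $\omega^{j+1}\oplus1$ for some $2\leq j\leq p-5$.
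\end{itemize}

The representation attached to Ramanujan's $\Delta$ has $j=10$. It shows that (H) holds for every $N$ if $p\geq17$ and $p\nmid691\,\tau(p)$, for example if $p=17$. The ghost theorem determines the slopes of the $\bar r$-part of $D$, and in even weights these are integers. It does not determine the fields generated by eigenvalues that share a slope.

\subsection{Main results of this article}
We call a finite extension $K/\Q_p$ \emph{allowed} if it is a tower of quadratic extensions and, when $p\equiv3\bmod4$, it is also unramified.

\begin{theoremM}
Assume \textup{(H)}. Let $\nu$ be even and let $\kappa\in\Z_p\setminus2\Z$. For every allowed field $K$, the series $D(\kappa,\nu;T)$ has a zero $\beta$ with $K\subset\Q_p(\beta)$.
\end{theoremM}

Thus the splitting field of $D(\kappa,\nu;T)$ is infinite, and it is infinitely ramified if $p\equiv1\bmod4$. Note that $\kappa$ can be any odd integer. We know of no earlier weight in which this splitting field was shown to be infinite.

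\begin{corollaryC}
Assume \textup{(H)} and $N\geq4$, and let $\nu$ be even.
\begin{enumerate}
\item For all but countably many $\kappa\in\Z_p$, every allowed field is contained in the field generated by a zero of $L(\kappa,\nu;T)$.
\item Every allowed field is contained in the field generated by a zero of $L(k,k;T)$ for some positive integer $k\equiv\nu\bmod p-1$.
\end{enumerate}
\end{corollaryC}

So both parts of question A have a negative answer. There are three things that we do not prove. We say nothing about $\kappa\in2\Z$. We do not rule out cancellation in \eqref{unit} at a prescribed weight, so the countable set in corollary C could contain the integers. Finally, the zeros that we construct have integral slopes, so they do not contradict Wan's conjecture on denominators.

The proof rests on an approximate equation for the spectral curve near a large classical weight $k$. After the eigenvalue is rescaled to a variable $z$, the characteristic series is very close to a function of the single quantity $(z-z^{-1})/(\kappa-k)$. Passing from one classical weight to the next then replaces a rescaled eigenvalue $z$ by a solution $Z$ of $Z-Z^{-1}=\lambda z$, where we can prescribe $\lambda\in\Z_p^\times$. A long chain of classical weights, all $p$-adically close to $\kappa$, produces a long tower of quadratic extensions.

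We use the ghost theorem as a black box. The idea of combining the vanishing caused by newforms with expansions at the ghost zeros is taken from \cite{LTXZ2}. An \cite{An} used that vanishing to compute the slopes of $\mathcal L$-invariants. Near $z=\pm1$ the quantity above is, up to scaling, the logarithmic derivative that gives the $\mathcal L$-invariant \cite{Colm}.

\subsection{Organization}
Section \ref{def} states the ghost theorem and reformulates theorem M. Section \ref{gen} establishes the approximate equation, and section \ref{proofs} iterates it. The estimates for valuations of products are collected in section \ref{comb}, which does not depend on sections \ref{gen} and \ref{proofs}.

\section{Definitions}\label{def}

\subsection{Notation}
From now on we assume (H), and we fix an even $\nu$ and $\kappa\in\Z_p\setminus2\Z$. We twist $\bar r$ by a power of $\omega$ so that its modular lifts of level $\Gamma_0(N)$ have weights congruent to $\nu$ modulo $p-1$. Let $v$ be the valuation on $\Cp$ with $v(p)=1$, and let $\mathcal O$ be its valuation ring. Implied constants depend only on $p$, $N$ and $\bar r$.

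For $\theta\in\Q$ we put $v_\theta(\sum_ja_jz^j)=\inf_j(v(a_j)+j\theta)$. For an integer $e$ and a rational $\rho\geq0$, a point $x$ is \emph{generic} on the circle $v(x-e)=\rho$ if
\[
v(x-e')=\min(\rho,v(e-e'))\qquad\text{for all }e'\in\Z.
\]
Generic points fill all but finitely many residue classes of the circle. So a bound for a meromorphic function at the generic points also bounds its Gauss norm.

\subsection{The ghost theorem}
Let $\mathcal W$ be the open disc of weights that belongs to $\nu$, with coordinate $w$, where $w_k=\exp(p(k-2))-1$. Let $C(w,T)$ be the characteristic series of $U_p$ on the $\bar r$-part of the overconvergent cusp forms of tame level $\Gamma_0(N)$. It is a factor of $D$.

To each integer $k\geq2$ with $k\equiv\nu\bmod p-1$, section 4 of \cite{LTXZ1} attaches dimensions $d_k^{\rm Iw}$ and $d_k^{\rm ur}$. We need the following consequences of the formulas given there. The weights with $d_k^{\rm Iw}>0$ can be written as
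\[
k(c)=k_0+(p-1)c\quad(c\geq1),\qquad\text{where }k_0\text{ is even and }d^{\rm Iw}_{k(c)}=2c.
\]
The function $u(c)=d^{\rm ur}_{k(c)}$ is non-decreasing, and it satisfies $0\leq u(c)\leq c$ and $u(c+p+1)=u(c)+2$. Put
\begin{gather*}
m_n(e)=\max\bigl(0,\min(n-u(e),\,2e-u(e)-n)\bigr),\\
G(w,T)=\sum_{n\geq0}\prod_{e\geq1}(w-w_{k(e)})^{m_n(e)}\,T^n .
\end{gather*}
For $x\in\mathcal O$ we write $k(x)=k_0+(p-1)x$, and we write $C(x,T)$ for $C(w_{k(x)},T)$. At this weight the $n$th coefficient of $G$ has the same valuation as
\[
g_n(x)=\prod_{e\geq1}\bigl(p(x-e)\bigr)^{m_n(e)}.
\]

\begin{theorem}[Liu--Truong--Xiao--Zhao]\label{ghost}
There is an integer $m(\bar r)\geq1$ such that the following hold.
\begin{enumerate}
\item For every $w\in\mathcal W(\Cp)$, the positive slopes of $C(w,T)$ are those of $G(w,T)$, each repeated $m(\bar r)$ times.
\item For $0\leq i\leq c-u(c)$, the value of the rational function $g_{c+i}/g_{c-i}$ at $x=c$ has valuation $(k(c)-2)i$.
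\item Let $c$ be large and $k=k(c)$. The first $u(c)$ slopes of $G(w_k,T)$ are at most $\frac{k-1}{p+1}$, the next $2(c-u(c))$ equal $\frac k2-1$, and the others are at least $\frac{p(k-1)}{p+1}$.
\end{enumerate}
\end{theorem}

Part (1) is theorem 1.3 of \cite{LTXZ2}. Parts (2) and (3) are contained in propositions 4.18 and 4.28 of \cite{LTXZ1}.

Let $\gamma=2m(\bar r)$. The multiplicities of the slope $0$ in $C$ and in $G$ do not depend on the weight. So there is an integer $j_0$ such that $P(x,T)=T^{j_0}C(x,T)\,C(x,-T)$ satisfies
\begin{equation}\label{gauss}
v_{-\theta}\bigl(P(x,\cdot)\bigr)=\gamma\min_{n\geq0}\bigl(v(g_n(x))-n\theta\bigr)\qquad(x\in\mathcal O,\ \theta\geq0).
\end{equation}

\subsection{More notation}
For a large integer $c$, define positive integers $a=a(c)$ and $b=b(c)$ by
\[
c+a=\max\{e\mid u(e)<c\},\qquad c-b=\min\{e\mid 2e-u(e)\geq c\}.
\]
The properties of $u$ give
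\begin{equation}\label{period}
a(c+2)=a(c)+p-1,\qquad b(c+2p)=b(c)+p-1.
\end{equation}
We define
\begin{align*}
A_c(x)&=p^{k(c)/2-1}\prod_{i=1}^{a}\Bigl(1-\frac{x-c}{i}\Bigr)\prod_{i=1}^{b}\Bigl(1+\frac{x-c}{i}\Bigr)^{-1}\in\Q(x),\\
\Phi_c(x,z)&=g_c(x)^{-\gamma}\,\bigl(A_c(x)z\bigr)^{\gamma c}\,P\Bigl(x,\frac1{A_c(x)z}\Bigr).
\end{align*}
The difference $m_c(e)-m_{c-1}(e)$ is $1$ for $c\leq e\leq c+a$, is $-1$ for $c-b\leq e<c$, and is $0$ otherwise. Therefore
\begin{equation}\label{ratio}
g_c(x)/g_{c-1}(x)=\text{constant}\cdot(x-c)A_c(x).
\end{equation}
For $x\notin\Z$ and $z\neq0$, we have $\Phi_c(x,z)=0$ if and only if one of $\pm1/(A_c(x)z)$ is a zero of $C(x,T)$.

Define $\xi\in\Z_p$ by $k(\xi)=\kappa$. The assumption $\kappa\notin2\Z$ says that
\[
\zeta=\tfrac{p-1}{2}\,\xi\notin\Z.
\]
We call a positive integer $s$ \emph{good} if $v(\zeta+i)\leq s$ for all integers $i$ with $|i|<p^s/2$. By lemma \ref{good} there are infinitely many good $s$.

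A point $x\in\mathcal O\setminus\Z$ is \emph{admissible} for $c$ if
\[
v(x-e)\leq\tfrac12|e-c|\qquad\text{for all integers }e\neq c\text{ with }1\leq e\leq pc.
\]
It is \emph{weakly admissible} if this holds without the factor $\frac12$. Generic points of circles centered at $c$ are admissible.

For $\varepsilon\in p\Z_p\setminus\{0\}$, we call a pair $(c,x)$ \emph{$\varepsilon$-adapted} if $c$ is even, $x$ is admissible for $c$, and
\[
v(x-\xi)\geq2v(\varepsilon),\qquad v(x-c-\varepsilon)\geq2v(\varepsilon).
\]
In that case $v(x-c)=v(\xi-c)=v(\varepsilon)$. A unit $z\in\overline\Z_p^\times$ is \emph{attainable} if for every $M\geq1$ there is an $\varepsilon$ with the following property: for all $\varepsilon$-adapted pairs $(c,x)$ with $c$ large enough, $\Phi_c(x,\cdot)$ has a zero $z'$ with $v(z'-z)\geq M$. We deduce theorem M from the next statement.

\begin{theoremMp}
The number $1$ is attainable. If $z$ is attainable, $\lambda\in\Z_p^\times$ and $Z-Z^{-1}=\lambda z$, then $Z$ is attainable.
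\end{theoremMp}

\section{General results about zeros near a classical weight}\label{gen}

In this section $s$ is good and large, and $c$ is an integer that is large in terms of $s$ and satisfies $v(c-\xi)>s$. We write
\[
B=\{x\mid v(x-c)\geq s+1\},\qquad y=y(x,z)=\frac{z-z^{-1}}{x-c}.
\]
We let $h$ be the piecewise linear function of lemma \ref{trop}, which describes the size of $\Phi_c$ on $B$.

\begin{lemma}\label{vanish}
Let $k=k(c)$. The function $P$ vanishes to order at least $\gamma(c-u(c))$ at each of the two points $(x,T)=(c,\pm p^{1-k/2})$.
\end{lemma}

\begin{proof}
By theorem \ref{ghost}, the subspace of slope $\frac k2-1$ in weight $k$ has dimension $\gamma(c-u(c))$, and the slope $\frac k2$ does not occur. This subspace is classical by \cite{Col1}. It contains no $p$-old eigenform, since the other $p$-stabilization would have slope $\frac k2$. So it is $p$-new, and $U_p^2=p^{k-2}$ on it. Let $d_\pm$ be the dimensions of the eigenspaces for $\pm p^{k/2-1}$.

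Near each of the two points, $C$ is a unit times the determinant of $1-TU_p$ on a finite free module, by the Riesz theory of \cite{Col2}. The determinant of a matrix of analytic functions vanishes at a point to order at least the corank there. So $C$ vanishes to order at least $d_\pm$, and $C(x,T)C(x,-T)$ vanishes to order at least $d_++d_-$ at both points.
\end{proof}

\begin{lemma}\label{approx}
There is a polynomial $F\in\Cp[y]$ with the following property. Let $x\in B$ be admissible, let $z\in\Cp^\times$, and let $R\leq2s^7$ be rational. If $v(y)\geq-R$ and $|v(z)|\leq R-s-1$, then
\begin{equation}\label{main}
v\bigl(\Phi_c(x,z)-F(y)\bigr)\geq h(R)+R-|v(z)|-O(s).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi_c=\sum_j\varphi_j(x)z^j$. Each $\varphi_j$ is meromorphic on $B$, and its poles are integers in $[1,pc]$. Let $\psi_j$ be the sum of its principal parts at the poles other than $c$, and let $\Psi=\sum_j\psi_j(x)z^j$.

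We first show that
\begin{equation}\label{far}
v_\theta(\Psi(x,\cdot))\geq0\qquad\text{for admissible }x\in B\text{ and }|\theta|\leq2s^7.
\end{equation}
For each integer $e\neq c$ in $[1,pc]\cap B$, let $V_e$ be the open disc $v(x-e)>|e-c|$. It lies in $B$ and does not contain $c$. Suppose that $V_e$ is maximal among these discs. A generic point $x'$ of its boundary circle is weakly admissible, because a violation at $e'$ would give $V_e\subsetneq V_{e'}$. Also $v(x'-c)=v(e-c)\leq\log_p|e-c|$. So lemma \ref{trop}(1) gives
\[
v_\theta(\Phi_c(x',\cdot))\geq-O\bigl((\log_p|e-c|+s^7)^2\bigr).
\]
The sum of the principal parts of $\varphi_j$ in $V_e$ is a series in negative powers of $x-e$. By Cauchy's estimate, its Gauss norm on the boundary circle is at most that of $\varphi_j$. At an admissible $x$ we have $v(x-e)\leq\frac12|e-c|$, so the valuation there is larger by at least $\frac12|e-c|$. Since $|e-c|\geq p^{s+1}$, this gain exceeds the loss in the last display. Summing over the maximal discs, which are disjoint, proves \eqref{far}.

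The coefficients of $\Phi_c-\Psi$ have no poles in $B$ other than $c$, so we can expand
\[
\Phi_c-\Psi=\sum_{i\leq\gamma(c-u(c))}(x-c)^{-i}G_i(z).
\]
Apply lemma \ref{trop}(1) and \eqref{far} at the generic points of the circle $v(x-c)=s+1$. Since $h\leq0$, we get
\begin{equation}\label{Gi}
v_\theta(G_i)\geq i(s+1)+h(s+1+|\theta|)\qquad\text{whenever }s+1+|\theta|\leq2s^7.
\end{equation}
By \eqref{far}, \eqref{Gi} and lemma \ref{trop}(2), the sum of $\Psi$ and the terms with $i\leq0$ satisfies the bound in \eqref{main}.

For $i\geq1$, the function $G_i$ is a polar coefficient of $\Phi_c$ itself along $x=c$, so it is analytic on $\Cp^\times$. Since $A_c(c)=p^{k(c)/2-1}$, lemma \ref{vanish} shows that $(x-c)^{\gamma(c-u(c))}\Phi_c$ vanishes to order at least $\gamma(c-u(c))$ at $(c,\pm1)$. Hence $G_i$ vanishes to order at least $i$ at $z=\pm1$, and we can write
\[
(x-c)^{-i}G_i(z)=y^iH_i(z),\qquad H_i(z)=\sum_jH_{ij}z^j\ \text{ analytic on }\Cp^\times.
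\]
Let $\Theta=R-s-1$. We have $v_{\pm\Theta}(z-z^{-1})=-\Theta$, so \eqref{Gi} gives $v_{\pm\Theta}(H_i)\geq h(R)+iR$. In other words
\[
v(H_{ij})\geq h(R)+iR+|j|\Theta.
\]
Therefore $v\bigl(y^i(H_i(z)-H_{i0})\bigr)\geq h(R)+\Theta-|v(z)|$, and $F(y)=\sum_{i\geq1}H_{i0}\,y^i$ has the required property.
\end{proof}

\begin{lemma}\label{zeros}
The polynomial $F$ has the following properties.
\begin{enumerate}
\item Every subinterval of $[s^4,s^7]$ of length $s^2/2$ contains $-v(y_0)$ for some zero $y_0$ of $F$.
\item Let $x$ be admissible with $v(x-c)=s^4$. Suppose that $\Phi_c(x,z)=0$ and $s^4-s^7\leq v(z)<0$. Then $F$ has a zero $y_0$ with $v(y(x,z)/y_0-1)\geq s$.
\item Let $y_0$ be a zero of $F$ with $R=-v(y_0)\in[s^4,s^7]$. Let $x$ be admissible with $R\leq v(x-c)\leq R+s^2$, and let $z_0-z_0^{-1}=(x-c)y_0$. Then $\Phi_c(x,\cdot)$ has a zero $z$ with $v(z-z_0)\geq2s^2$.
\end{enumerate}
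\end{lemma}

\begin{proof}
Let $R\in[s^2,2s^7]$ be rational, and let $x$ be generic on the circle $v(x-c)=R$. As $z$ runs over the units, $y$ runs over the disc $v(y)\geq-R$. By lemma \ref{trop}(1) the infimum of $v(\Phi_c(x,z))$ is $h(R)$, and by \eqref{main} the same is true for $v(F(y))$. Thus $v_{-R}(F)=h(R)$.

By the theory of Newton polygons and lemma \ref{trop}(3), part (1) holds, and $F$ has $O(s)$ zeros on each circle $v(y)=-R$ with $R\in[s^4,s^7]$. On such a circle we have
\begin{equation}\label{factor}
v(F(y))=h(R)+\sum_{y_1}v(1-y/y_1),
\end{equation}
where $y_1$ runs over the zeros on that circle, with multiplicity.

In part (2) we have $R=-v(y)=s^4+|v(z)|$. So \eqref{main} gives $v(F(y))\geq h(R)+s^4-O(s)$. One of the $O(s)$ terms of the sum in \eqref{factor} is then at least $s$.

In part (3), $z_0$ is a unit. Let $V$ be the disc $v(z-z_0)\geq2s^2$. For each zero $y_1$ with $v(y_1)=-R$, choose a unit $z_1$ with $z_1-z_1^{-1}=(x-c)y_1$. Then
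\[
y-y_1=\frac{(z-z_1)(z+z_1^{-1})}{z\,(x-c)}.
\]
Taking $y_1=y_0$ shows that $v(y)=-R$ on $V$. For every $y_1$, the Gauss valuation of $1-y/y_1$ on $V$ is at most $4s^2$. So the Gauss valuation of $F(y)$ on $V$ is at most $h(R)+O(s^3)$. By \eqref{main}, that of $\Phi_c-F(y)$ is at least $h(R)+s^4-O(s)$. Hence $\Phi_c(x,\cdot)$ has as many zeros in $V$ as $F(y)$, which vanishes at $z_0$.
\end{proof}

\section{Proofs}\label{proofs}

The next two subsections together prove theorem M$'$.

\subsection{The number $1$ is attainable}
Given $M$, take a large good $s\geq M$ and put $\varepsilon=p^{2s^4}$. Let $(c,x)$ be $\varepsilon$-adapted with $c$ large, so that section \ref{gen} applies. By lemma \ref{zeros}(1), $F$ has a zero $y_0$ with $s\leq v((x-c)y_0)\leq s^2$. The equation $z_0-z_0^{-1}=(x-c)y_0$ then has a solution with $v(z_0-1)\geq s$. By lemma \ref{zeros}(3), $\Phi_c(x,\cdot)$ has a zero $z$ with $v(z-1)\geq s$.

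\subsection{If $z$ is attainable, $\lambda\in\Z_p^\times$ and $Z-Z^{-1}=\lambda z$, then $Z$ is attainable}
Fix $M$. Let $\varepsilon$ be given by the attainability of $z$ with precision $2M$, and let $s$ be good and large in terms of $\varepsilon$ and $M$. By lemma \ref{choose}(1) there is an even $d\in[s^5,2s^5]$ with
\begin{equation}\label{d}
v(d-\varepsilon)\geq2v(\varepsilon),\qquad v(d-i)\leq\tfrac12|i|\quad\text{for all integers }i\neq0,d.
\end{equation}
Let $q\in\Q^\times$ be attached to $s$ and $d$ by lemma \ref{quotient}, and put
\[
\varepsilon'=\lambda/q,\qquad R=v(\varepsilon')=\tfrac{p-1}{2}d+O(s)\in[2s^4,s^7].
\]
We show that $\varepsilon'$ works for $Z$ with precision $M$. Let $(c,x)$ be $\varepsilon'$-adapted with $c$ large. Then $v(c-\xi)=v(x-c)=R$, so section \ref{gen} applies to $c$.

Choose an auxiliary point $x'$ that is generic on the circle $v(x'-c)=s^4$. It is admissible for $c$. It is also admissible for $c-d$. Indeed, for $e=c-d+i$ we have $v(x'-e)=\min(s^4,v(d-i))$. For $i\neq0$ this is at most $\frac12|i|$, by \eqref{d} if $i\neq d$ and because $d\geq s^5$ if $i=d$. Moreover $v(x'-\xi)=s^4\geq2v(\varepsilon)$ and $v(x'-(c-d)-\varepsilon)\geq2v(\varepsilon)$. So the pair $(c-d,x')$ is $\varepsilon$-adapted, and $\Phi_{c-d}(x',\cdot)$ has a zero $z'$ with $v(z'-z)\geq2M$.

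The same zero of $P(x',\cdot)$ gives the zero
\[
z''=z'A_{c-d}(x')/A_c(x')
\]
of $\Phi_c(x',\cdot)$. By lemma \ref{quotient},
\[
z''\in qz\,(x'-c)\,(1+p^{2M}\mathcal O).
\]
In particular $v(z'')=s^4-R\leq-s^4$, and therefore
\[
y(x',z'')=\frac{z''}{x'-c}\,\bigl(1-(z'')^{-2}\bigr)\in qz\,(1+p^{2M}\mathcal O).
\]
By lemma \ref{zeros}(2), $F$ has a zero $y_0\in qz(1+p^{2M}\mathcal O)$.

We now return to the point $x$. Since $x-c\in\varepsilon'(1+p^R\mathcal O)$, the unit $t=(x-c)y_0$ is congruent to $\lambda z$ modulo $p^{2M}$. Let $z_0$ and $-z_0^{-1}$ be the solutions of $X-X^{-1}=t$. Then
\[
(Z-z_0)(Z+z_0^{-1})=Z(\lambda z-t),
\]
so we can choose $z_0$ with $v(Z-z_0)\geq M$. By lemma \ref{zeros}(3), $\Phi_c(x,\cdot)$ has a zero that is congruent to $Z$ modulo $p^M$. This completes the proof of theorem M$'$.

\begin{proof}[Proof that theorem M$'$ implies theorem M]
Let $z$ be attainable. Take $M$ large, and let $\varepsilon$ be as in the definition. By lemma \ref{choose}(2) there are arbitrarily large $c$ such that $(c,\xi)$ is $\varepsilon$-adapted. So $C(\xi,T)$ has a zero $\beta=\pm1/(A_c(\xi)z')$ with $v(z'-z)\geq M$. Since $A_c(\xi)\in\Q_p^\times$, Krasner's lemma gives $\Q_p(z)\subset\Q_p(z')=\Q_p(\beta)$. It remains to embed each allowed field in some $\Q_p(z)$ with $z$ attainable.

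Call $Z$ a \emph{descendant} of $z$ if it arises from $z$ by finitely many of the steps in theorem M$'$. Then $\Q_p(Z)$ is a tower of quadratic extensions of $\Q_p(z)$. Let $S\subset\overline\F_p^\times$ be the set of residues of the descendants of a unit $z$. It contains the preimage of $\F_p^\times S$ under the map $X\mapsto X-X^{-1}$, and all but two fibers of this map have two elements. If $S$ were finite, we would have
\[
|S|\geq2|\F_p^\times S|-2\geq|S|+(p-1)-2,
\]
which is absurd. So the residue degrees of the descendants of $z$ are unbounded. Taking $z=1$ settles the case where $K$ is unramified.

Now suppose that $p\equiv1\bmod4$, and let $\iota\in\Z_p$ be a square root of $-1$. If $Z-Z^{-1}=t$ then $(Z-\iota)^2=Z(t-2\iota)$. Define attainable units $z_1,z_2,\dots$ by
\[
z_1-z_1^{-1}=2\iota+p,\qquad z_{j+1}-z_{j+1}^{-1}=2z_j.
\]
Then $v(z_j-\iota)=2^{-j}$. Let $K_\infty$ be the union of the unramified extensions of $\Q_p$ of $2$-power degree. Its residue field is quadratically closed, so $K_\infty$ and each of its totally ramified extensions of $2$-power degree have exactly one quadratic extension. Thus the towers of quadratic extensions of $K_\infty$ form a chain, and the fields $K_\infty(z_j)$ exhaust it. Any allowed $K$ therefore lies in $K'(z_j)$ for some $j$ and some finite $K'\subset K_\infty$. If $Z$ is a descendant of $z_j$ of large enough residue degree, then $\Q_p(Z)$ contains $K'(z_j)$.
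\end{proof}

\begin{proof}[Proof that theorem M implies corollary C]
The proof above produces zeros of the factor $C$ of $D$. We apply it in the disc $\mathcal W$ that belongs to $\nu+2$. Let $\mathcal Z\subset\mathcal W\times\mathbb G_m$ be the reduced zero locus of $C$. View the denominator of \eqref{unit} as an analytic function $D^-$ on $\mathcal Z$. Since $U_p$ has integral eigenvalues, $D^-$ does not vanish where $v(T)>-1$.

Over the annulus $0<v(w)<1$, the $n$th coefficient of $G$ has valuation $v(w)\deg g_n$. By theorem \ref{ghost}(1), the part of $\mathcal Z$ over this annulus is a disjoint union of pieces that are finite and flat over it, and $v(T)/v(w)$ is constant on each piece. Every irreducible component of $\mathcal Z$ is a Fredholm hypersurface (theorem 4.3.2 of \cite{Con}), so its image in $\mathcal W$ is Zariski open and non-empty. The component therefore contains an irreducible component of one of the pieces, and that surjects onto the annulus. Letting $v(w)$ tend to $0$ gives points with $v(T)>-1$.

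Hence $D^-$ vanishes identically on no component of $\mathcal Z$, and it has only countably many zeros. Remove from $\Z_p$ the corresponding values of $\kappa$, and also the even integers. For the remaining $\kappa$, no zero of $C$ cancels in \eqref{unit}, which proves (1).

For (2), fix one of these $\kappa$, and a zero $\beta$ of $C$ with $K\subset\Q_p(\beta)$. Let $k\equiv\nu\bmod p-1$ be a positive integer close enough to $\kappa$. By continuity the numerator of $L(k,k;T)$ has a zero close to $\beta$ at which the denominator does not vanish. We conclude by Krasner's lemma.
\end{proof}

\section{Combinatorics}\label{comb}

\begin{lemma}\label{good}
There are infinitely many good $s$. If $s$ is good and large, $c$ is large and $v(c-\xi)>s$, then
\[
v(a(c)+i)\leq s,\qquad v(b(c)+i)\leq s\qquad\text{for all integers }|i|\leq s^9.
\]
\end{lemma}

\begin{proof}
Let $i_s$ be the integer with $|i_s|<p^s/2$ and $i_s\equiv-\zeta\bmod p^s$. Since $\zeta\notin\Z$, we have $i_{s+1}\neq i_s$ for infinitely many $s$, and these $s$ are good. By \eqref{period}, each of the integers $a(c)+i$ and $p(b(c)+i)$ has the form $\frac{p-1}{2}c+i'$ with $i'\in\Z$ and $i'=O(s^9)$. This is congruent to $\zeta+i'$ modulo $p^{s+1}$, so its valuation is at most $s$.
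\end{proof}

\begin{lemma}\label{trop}
Let $s$ be good and large, and let $c$ be large in terms of $s$ with $v(c-\xi)>s$. There is a concave piecewise linear function $h\leq0$ on $[0,\infty)$ with the following properties.
\begin{enumerate}
\item Let $x$ be weakly admissible for $c$, with $\rho=v(x-c)\geq s+1$, and let $\rho+|\theta|\leq\sqrt c$. Then $v_\theta(\Phi_c(x,\cdot))\geq-O((\rho+|\theta|)^2)$. If $\rho+|\theta|\leq2s^7$, then
\[
v_\theta(\Phi_c(x,\cdot))=h(\rho+|\theta|).
\]
\item We have $h(R')-h(R)\geq R-R'-O(s)$ for $0\leq R'\leq R$.
\item On $[s^2,2s^7]$, the slope of $h$ drops by $O(s)$ at each break point, and the intervals on which $h$ is linear have length $O(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\notin\Z$ with $\rho=v(x-c)\geq s+1$, and let $\alpha=v(A_c(x))$. Put $v_e=v(x-e)$ for $1\leq e\leq pc$ and $v_e=0$ for $e>pc$. Define
\[
f_n=\sum_{e\geq1}m_n(e)(1+v_e),\qquad\mu_n=f_n-f_{n-1}.
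\]
Then $v(g_n(x))\geq f_n$. Equality holds for $n\leq c+s^8$, because $u(e)>c+s^8$ for $e>pc$.

Let $E_n$ be the disjoint union of $\{e\mid u(e)=n\}$ and $\{e\mid2e-u(e)=n\}$. Taking second differences of $m_n(e)$ gives, for $n\geq1$,
\begin{equation}\label{second}
\mu_{n+1}-\mu_n=\sum_{e\in E_n}(1+v_e)-2(1+v_n).
\end{equation}
We have $|E_n|=O(1)$. If $I$ consists of $\ell$ consecutive positive integers, then $\sum_{n\in I}|E_n|\geq\frac{p+1}{2}\ell-O(1)$. Choose $n_0\in I$ with $v_{n_0}$ maximal. Then $v_n\leq v(n-n_0)$ for the other $n\in I$, and the product of these differences divides $(\ell-1)!$. Hence $\sum_{n\in I}v_n\leq\frac{\ell}{p-1}+v_{n_0}$. Since $p\geq11$, we obtain
\begin{equation}\label{growth}
\sum_{n\in I}(\mu_{n+1}-\mu_n)\geq3\ell-2\max_{n\in I}v_n-O(1).
\end{equation}

Suppose that $|n-c|\leq s^8$. For $e\in E_n$, the integer $e-c$ is $a(c)+O(s^8)$ or $-b(c)+O(s^8)$. So $v_e=v(c-e)\leq s$ by lemma \ref{good}. Also $v_n=v(c-n)\leq s$ if $n\neq c$, while $v_c=\rho$. By \eqref{ratio} and \eqref{second} there are constants $\delta_i,\delta_i'$, independent of $x$, such that
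\[
\mu_{c+1-i}=\alpha+\rho-\delta_i,\qquad\mu_{c+i}=\alpha-\rho+\delta_i'\qquad(1\leq i\leq s^8).
\]
Thus $f_{c+i}-f_{c-i}=2i\alpha+\sum_{j\leq i}(\delta_j'-\delta_j)$. As $x$ tends to $c$, $\alpha$ tends to $k(c)/2-1$. So theorem \ref{ghost}(2) gives $\delta_i'=\delta_i$ for all $i$. From \eqref{second} and \eqref{growth} we now get
\begin{equation}\label{delta}
\delta_1=O(s),\qquad\delta_{i+1}-\delta_i=O(s),\qquad\delta_{i+\ell}-\delta_i\geq3\ell-O(s).
\end{equation}
We define
\[
h(R)=\gamma\min_{0\leq i\leq s^8}(\delta_1+\dots+\delta_i-iR).
\]
For $R>\delta_1$ the slope of $h$ is at most $-1$, which gives (2). For $R\in[s^2,2s^7]$, an index $i$ that attains the minimum satisfies $0<i<s^8$ and $\delta_i\leq R\leq\delta_{i+1}$. By \eqref{delta}, a given $i$ does so on an interval of length $O(s)$, and two indices that do so for the same $R$ differ by $O(s)$. This gives (3).

To prove (1), assume that $x$ is weakly admissible. Apply \eqref{growth} to the intervals adjacent to $c$, on which $\max v_n\leq\ell$. We get
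\[
\mu_{c+1+\ell}\geq\mu_{c+1}+\ell-O(1),\qquad\mu_{c-\ell}\leq\mu_c-\ell+O(1).
\]
Since $\mu_1\geq0$, the second inequality gives $\alpha\geq c-\rho-O(s)$. So $\alpha+\theta\geq0$, and \eqref{gauss} yields
\[
v_\theta(\Phi_c(x,\cdot))=\gamma\min_{n\geq0}\tau_n,\qquad\tau_n=v(g_n(x))-f_c-(n-c)(\alpha+\theta).
\]
For $0\leq i\leq s^8$ we have $\tau_{c\pm i}=\delta_1+\dots+\delta_i-i(\rho\pm\theta)$. For all $i$, the two inequalities for $\mu$ give
\[
\tau_{c\pm i}\geq\tfrac12i^2-i\bigl(\rho+|\theta|+O(s)\bigr).
\]
This proves the lower bound in (1). If $\rho+|\theta|\leq2s^7$, it also shows that the terms with $i>s^8$ are positive, so the minimum is $h(\rho+|\theta|)$.
\end{proof}

\begin{lemma}\label{quotient}
Let $s$ be good and large, and let $d\in[s^5,2s^5]$ be even. There is a $q\in\Q^\times$ with $v(q)=-\frac{p-1}{2}d+O(s)$ such that
\[
\frac{A_{c-d}(x)}{(x-c)A_c(x)}\in q\,(1+p^s\mathcal O)
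\]
for all large even $c$ with $v(c-\xi)\geq s^4$ and all $x\notin\Z$ with $v(x-c)\geq s^4$.
\end{lemma}

\begin{proof}
All these $c$ lie in one class modulo $2p$. Write $a=a(c)$, $b=b(c)$ and $t=x-c$. By \eqref{period}, the integers
\[
d_1=a-a(c-d)=\tfrac{p-1}{2}d,\qquad d_2=b-b(c-d)=\tfrac{p-1}{2p}d+O(1)
\]
do not depend on $c$. After cancelling common factors, the quotient in the statement becomes
\[
p^{-d_1}\,\frac{\prod_{i=1}^{d-1}(i+t)\ \prod_{i=1}^{d}(i+t)\ \prod_{i=0}^{d_1-1}(a-i)}
{\prod_{i=0}^{d+d_1-1}(a-i-t)\ \prod_{i=1}^{d-d_2}(b+i+t)\ \prod_{i=0}^{d_2-1}(b-i)}.
\]
Let $q$ be the value of this expression at $t=0$ for one particular $c$. By lemma \ref{good}, each factor is then an integer of valuation at most $s$. For any other $c$ and $x$, the quantities $a$, $b$ and $t$ change by elements of valuation at least $s^4-1$. So each factor is multiplied by an element of $1+p^s\mathcal O$.

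A product of $\ell\leq p^s$ consecutive integers, each of valuation at most $s$, has valuation $\frac{\ell}{p-1}+O(s)$. The numerator of $q$ has $2d+d_1-1$ factors and the denominator has $2d+d_1$, in six such products altogether. Hence $v(q)=-d_1+O(s)$.
\end{proof}

\begin{lemma}\label{choose}
Let $\varepsilon\in p\Z_p\setminus\{0\}$.
\begin{enumerate}
\item For every large $s$ there is an even $d\in[s^5,2s^5]$ that satisfies \eqref{d}.
\item There are arbitrarily large $c$ such that $(c,\xi)$ is $\varepsilon$-adapted.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=v(\varepsilon)$, let $\eta\in\Z_p$, and let $X$ and $Y$ be positive integers with $X>4p^{2\rho}(2Y+1)$. We claim that among any $X$ consecutive integers there is an even $e$ with
\[
v(\eta-e-\varepsilon)\geq2\rho,\qquad v(\eta-e-i)\leq\tfrac12|i|\quad\text{for }0<|i|\leq Y.
\]
At least $X/(2p^{2\rho})-1$ even integers satisfy the first condition. For them $v(\eta-e)=\rho$, so the second condition can fail only if $v(i)=\rho$, which forces $|i|\geq p^\rho$. Each such $i$ excludes at most $Xp^{-|i|/2}+1$ integers. The total number excluded is at most
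\[
3Xp^{-p^\rho/2}+2Y\leq X/(4p^{2\rho})+2Y,
\]
and the claim follows.

For (1), take $\eta=0$, $e=-d$, $X=s^5$ and $Y=s$. For $|i|>s$ and $i\neq d$ we have $v(d-i)\leq\log_p(2s^5+|i|)\leq\frac12|i|$.

For (2), let $s$ be good and large. Take $\eta=\xi$, $X=p^{s-3}$ and $Y=2s$, and let $c\in[X,2X)$ be given by the claim. If $1\leq e\leq pc$, then $v(\xi-e)=v(\zeta-\frac{p-1}{2}e)\leq s$ because $s$ is good. This gives the admissibility condition for $|e-c|>2s$, and the claim gives it for $0<|e-c|\leq2s$.
\end{proof}

\begin{thebibliography}{LTXZ2}
\bibitem[An]{An} J.~An, \emph{Distribution of slopes for $\mathcal L$-invariants}, preprint.
\bibitem[BC]{BC} K.~Buzzard and F.~Calegari, \emph{Slopes of overconvergent $2$-adic modular forms}, Compos. Math. \textbf{141} (2005).
\bibitem[BP]{BP} J.~Bergdall and R.~Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).
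\bibitem[Buz]{Buz} K.~Buzzard, \emph{Questions about slopes of modular forms}, Ast\'erisque \textbf{298} (2005).
\bibitem[Col1]{Col1} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996).
\bibitem[Col2]{Col2} R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997).
\bibitem[Colm]{Colm} P.~Colmez, \emph{Invariants $\mathcal L$ et d\'eriv\'ees de valeurs propres de Frobenius}, Ast\'erisque \textbf{331} (2010).
\bibitem[Con]{Con} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999).
\bibitem[Dwo]{Dwo} B.~Dwork, \emph{Normalized period matrices II}, Ann. of Math. \textbf{98} (1973).
\bibitem[LTXZ1]{LTXZ1} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{A local analogue of the ghost conjecture of Bergdall--Pollack}, arXiv:2206.15372.
\bibitem[LTXZ2]{LTXZ2} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
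\bibitem[LWX]{LWX} R.~Liu, D.~Wan and L.~Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. \textbf{166} (2017).
\bibitem[Wan1]{Wan1} D.~Wan, \emph{A quick introduction to Dwork's conjecture}, arXiv:math/9811190.
\bibitem[Wan2]{Wan2} D.~Wan, \emph{Dwork's conjecture on unit root zeta functions}, Ann. of Math. \textbf{150} (1999), 867--927.
\bibitem[WH]{WH} D.~Wan and C.~D.~Haessig, \emph{On the $p$-adic Riemann hypothesis for the zeta function of divisors}, J. Number Theory \textbf{104} (2004).
\end{thebibliography}

\end{document}
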